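\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{assumption}[definition]{Assumption}
\theoremstyle{plain}\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\conv}{conv}
\numberwithin{equation}{section}

\title[Optimal regularity with finite entropy production]{Optimal regularity for multidimensional scalar conservation laws with finite entropy production}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Besov regularity of bounded solutions with finite entropy production to
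\[
\partial_t u+\dv_xF(u)=0
\]
in any space dimension. If $F$ is smooth and nonlinear of order $k$, then $u\in B^{1/p}_{p,\infty}$ locally, with $p=k+2$. If $F'$ is only Lipschitz and satisfies the condition of Lions, Perthame and Tadmor with exponent $\alpha$, the same holds with $p=1+2/\alpha$. Both results are optimal. The proof compares the subgraph of $u$ with its free transport, and it reaches the endpoint by a covering argument along Lagrangian curves.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the regularizing effect of the nonlinearity in the scalar conservation law
\begin{equation}\label{E_CL}
\partial_tu+\dv_xF(u)=0\qquad\mbox{in an open subset of }\R\times\R^d.
\end{equation}
Solutions are bounded, and we normalize them to take values in $[0,1]$. Following \cite{LPT94}, we consider the function $\chi(t,x,v)=\one_{v<u(t,x)}$ and the kinetic equation
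\begin{equation}\label{E_kin_intro}
\partial_t\chi+F'(v)\cdot\nabla_x\chi=\partial_v\mu .
\end{equation}
For entropy solutions $\mu$ is a nonnegative measure. We say that $u$ has \emph{finite entropy production} if \eqref{E_kin_intro} holds with a locally finite measure $\mu$ of arbitrary sign. This class contains the quasi-solutions of \cite{DOW03} and the bounded entropy solutions of balance laws with integrable source. It also appears in the study of large deviations \cite{BBMN10}.

The first regularity result for this class is due to Lions, Perthame and Tadmor \cite{LPT94}. Suppose that $F\in C^2$ and that, for some $\alpha\in(0,1]$,
\begin{equation}\label{E_LPT}
\big|\{v\in[0,1]:|\xi_0+\xi\cdot F'(v)|<\delta\}\big|\le C\delta^\alpha\qquad\mbox{for }\xi_0^2+|\xi|^2=1,\ \delta>0 .
\end{equation}
Then velocity averaging gives $u\in W^{s,q}_\loc$ for $s<\frac{\alpha}{2+\alpha}$ and $q<\frac{4+\alpha}{2+\alpha}$. These exponents were improved under further assumptions on the flux in \cite{JP02,TT07,GL19}, always with $q\le2$. For the generalized Burgers equation, every order of differentiability below the optimal one was obtained without averaging lemmas in \cite{COW08}. Entropy solutions without source form a smaller class, for which more differentiability was conjectured in \cite{LPT94} (see also \cite{Jun14}); we do not address that question.

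Write $u\in B^s_{q,\infty,\loc}$ if the increments of $u$ in all the variables satisfy $\|u(\cdot+z)-u\|_{L^q(K)}\le C_K|z|^s$ for every compact set $K$ and all small $z$. A shock belongs to this space only if $sq\le1$. An optimal estimate should therefore lie on the line $sq=1$, which the results above do not reach.

For convex fluxes in one space dimension the optimal estimate is known. De Lellis and Westdickenberg \cite{DW03} showed that for the Burgers equation one cannot have $s>\min\{1/3,1/q\}$. Golse and Perthame \cite{GP13} proved that $u\in B^{1/3}_{3,\infty,\loc}$ if $F$ is uniformly convex, and they also treated convex fluxes with power degeneracy. Another proof is given in \cite{GJO15}, and the planar eikonal equation is treated in \cite{GhL20}. These arguments use interaction identities that are specific to two independent variables. To our knowledge, no estimate with $sq=1$ was available for this class of solutions when $d\ge2$.

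We prove the optimal estimate in every dimension, with no convexity assumption.

\begin{theorem}\label{T_smooth}
Let $k\ge1$ and $F\in C^{k+1}([0,1];\R^d)$. Suppose that $F''(v),\dots,F^{(k+1)}(v)$ span $\R^d$ for every $v\in[0,1]$. Then every solution with finite entropy production satisfies
\[
u\in B^{1/p}_{p,\infty,\loc},\qquad p=k+2 .
\]
\end{theorem}

For smooth fluxes the assumption is equivalent to \eqref{E_LPT} with $\alpha=1/k$ (see \cite{Jun14,Sil19}). For the multidimensional Burgers equation, where $F'(v)=(v,v^2,\dots,v^d)$, we obtain $p=d+2$. For less regular fluxes the exponent is different.

\begin{theorem}\label{T_rough}
Let $F'$ be H\"older continuous on $[0,1]$ with exponent $\beta\in(0,1]$, and let \eqref{E_LPT} hold. Then every solution with finite entropy production satisfies
\[
u\in B^{1/p}_{p,\infty,\loc},\qquad p=1+\frac1\alpha+\frac1{\alpha\beta}.
\]
\end{theorem}

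Under the hypotheses of \cite{LPT94} we thus attain the endpoint $s=\frac\alpha{2+\alpha}$, and the integrability exponent rises from a number below $2$ to $1+2/\alpha\ge3$. Since $u$ is bounded, both theorems give $u\in B^{s}_{q,\infty,\loc}$ with $s=\min\{1/p,1/q\}$ for every $q\in[1,\infty)$. This range cannot be enlarged.

\begin{theorem}\label{T_optimal}
Let $F$ be any flux as in Theorem \ref{T_smooth}, let $k$ be the smallest admissible integer, and let $p=k+2$. Then \eqref{E_CL} has a weak solution with finite entropy production in a ball such that
\begin{equation}\label{E_not}
u\notin B^s_{q,\infty,\loc}\qquad\mbox{whenever }1\le q<\infty\mbox{ and }s>\min\{1/p,1/q\}.
\end{equation}
Moreover, for every $\alpha\in(0,1)$ and $\beta\in(0,1]$ there is a flux as in Theorem \ref{T_rough}, with $d=1$, for which the same conclusion holds with the exponent $p$ of that theorem.
\end{theorem}

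Our method comes from the work of Marconi \cite{Mar19} on the Lebesgue points of these solutions. He estimates the distance between the subgraph of $u$ and its free transport by the entropy production. He then joins two nearby points by a chain of characteristic segments at different levels $v$, and uses the monotonicity of $\chi$ in $v$. From the same estimate he constructs a Lagrangian representation of the subgraph, by curves along which $v$ has bounded variation; see also \cite{BBM17,AMT26}.

We use these three ingredients together. A chain with optimal parameters bounds the measure of the set where $|u(\cdot+z)-u|>h$ by $C|z|h^{-p}$. Summing this over dyadic values of $h$ would lose a logarithm, because each amplitude may use all of $\mu$. The new point is that this loss disappears if the count is made on each Lagrangian curve separately. A curve that has already been deflected by more than $h$ costs no more, at amplitude $h$, than a curve deflected by exactly $h$. A one-dimensional covering lemma then controls all amplitudes at once by the total variation of $v$ along the curve.

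\medskip
\noindent{\bf Structure of the paper.} Section \ref{S_prel} fixes the setting, reduces the two hypotheses on the flux to a single one, and contains the covering lemma. In Section \ref{S_weak} we compare the subgraph with its free transport at several scales simultaneously. Theorems \ref{T_smooth} and \ref{T_rough} are proved in Section \ref{S_reg}, and Theorem \ref{T_optimal} in Section \ref{S_opt}.

\section{Preliminaries and setting}\label{S_prel}
\subsection{Solutions with finite entropy production}
Time plays no special role, so we work in $\R^n$ with a flux $f\in C^1([0,1];\R^n)$. Equation \eqref{E_CL} corresponds to $n=d+1$ and $f(v)=(v,F(v))$. We extend $f$ to $\R$ so that $f'$ is constant on $(-\infty,0]$ and on $[1,\infty)$.

\begin{definition}
Let $\Omega\subset\R^n$ be open, let $u:\Omega\to[0,1]$ be measurable, and set $\chi(x,v)=\one_{v<u(x)}$. We say that $u$ has \emph{finite entropy production} if there is a locally finite signed Radon measure $\mu$ on $\Omega\times\R$ such that
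\begin{equation}\label{E_kin}
f'(v)\cdot\nabla_x\chi=\partial_v\mu\qquad\mbox{in }\mathcal D'(\Omega\times\R).
\end{equation}
\end{definition}

The left-hand side vanishes for $v\notin[0,1]$, so the extension of $f$ is irrelevant. We do not require $\dv f(u)=0$.

Let $B_R$ be the open ball of radius $R$ centered at the origin. Our statements are local, and \eqref{E_kin} is invariant under translations and dilations of $x$. We may therefore assume until the end of Section \ref{S_reg} that
\begin{equation}\label{E_M}
\Omega=B_4,\qquad M:=|\mu|\big(B_4\times(-2,3)\big)<\infty .
\end{equation}
We also set
\[
T:=\frac1{8n(1+\|f'\|_\infty)} .
\]
Lebesgue measure is denoted by $|\cdot|$, and $\conv$ stands for the convex hull.

\subsection{The nonlinearity assumption}
The following condition describes the curve $f'$ on an interval of length $h$, after a linear change of the variable $x$.

\begin{assumption}\label{A_f}
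There are $\beta\in(0,1]$ and $\kappa,\ell,m,\Lambda\ge1$ with the following property. For every closed interval $I\subset[0,1]$ of length $h>0$ there is an invertible matrix $A_I$ such that, with $a_I:=A_I^{-1}f'$,
\begin{enumerate}
\item $|A_I|\le\Lambda$ and $|A_I^{-1}|\le\Lambda h^{-\ell}$;
\item $|a_I(v)-a_I(v')|\le\Lambda\,(|v-v'|/h^m)^\beta$ for all $v,v'\in I$;
\item $\sup_{v\in G}|\xi\cdot a_I(v)|\ge\Lambda^{-1}(|G|/h)^\kappa$ for every unit vector $\xi$ and every nonempty measurable set $G\subset I$.
\end{enumerate}
\end{assumption}

For smooth fluxes the matrices $A_I$ are anisotropic dilations, similar to those in \cite[Section 3]{Sil19}.

\begin{lemma}\label{L_flux}
Let $f(v)=(v,F(v))$. Under the hypotheses of Theorem \ref{T_smooth}, Assumption \ref{A_f} holds with $\ell=k$ and $m=1$. Under those of Theorem \ref{T_rough}, it holds with $\ell=1/\alpha$ and $m=1/(\alpha\beta)$.
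\end{lemma}
\begin{proof}
In the second case take $A_I=h^{1/\alpha}\mathrm{Id}$ and $\kappa=1/\alpha$. Then (1) is clear and (2) is the H\"older continuity of $f'$. Property (3) holds because \eqref{E_LPT} gives $|G|\le C(\sup_G|\xi\cdot f'|)^\alpha$.

In the first case $f'(v),\dots,f^{(k+1)}(v)$ span $\R^n$ for every $v\in[0,1]$. For $I=[v_0,v_0+h]$, let $A_I$ be the symmetric positive definite matrix such that
\[
|A_I\xi|^2=\sum_{j=0}^kh^{2j}\big(\xi\cdot f^{(j+1)}(v_0)\big)^2 .
\]
By compactness of $[0,1]$ we have $ch^k|\xi|\le|A_I\xi|\le C|\xi|$, which gives (1).

Given a unit vector $\xi$, consider
\[
g(w):=\xi\cdot a_I(v_0+hw)=(A_I^{-1}\xi)\cdot f'(v_0+hw),\qquad w\in[0,1].
\]
Let $\omega$ be a nondecreasing modulus of continuity of $f^{(k+1)}$. Then
\[
\sum_{j=0}^kg^{(j)}(0)^2=1,\qquad|g^{(k)}(w)-g^{(k)}(w')|\le C\omega(h|w-w'|).
\]
Hence the functions $g$ form a relatively compact family in $C^k([0,1])$. This gives (2) with $m=\beta=1$.

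We claim that $\max_{0\le j\le k}|g^{(j)}(w)|\ge c>0$ on $[0,1]$, uniformly in $I$ and $\xi$. Indeed, $g$ is within $C\omega(h)$, in the $C^k$ norm, of its Taylor polynomial of degree $k$ at $0$. That polynomial lies in a fixed compact set of nonzero polynomials of degree at most $k$. This proves the claim for $h\le h_0$, with $h_0$ small. For $h\ge h_0$ it follows from the spanning condition and from $|A_I^{-1}\xi|\ge1/C$.

By equicontinuity, $[0,1]$ is the union of a bounded number of intervals, on each of which $|g^{(j)}|\ge c/2$ for some $j\le k$. We recall the classical sublevel estimate (see \cite[Section 2]{Sil19}): if $j\ge1$ and $|g^{(j)}|\ge1$ on an interval, then $\{|g|\le\delta\}$ has measure at most $C_j\delta^{1/j}$ in that interval. It follows that $|\{w\in[0,1]:|g(w)|\le\delta\}|\le C\delta^{1/k}$ for all $\delta>0$. This is (3) with $\kappa=k$.
\end{proof}

\subsection{A covering lemma}
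\begin{lemma}\label{L_cover}
Let $\tau_1,\dots,\tau_N$ and $s_1,\dots,s_N$ be positive numbers such that
\begin{equation}\label{E_scales}
\tau_{i+1}\le\tau_i/2,\qquad s_{i+1}\ge s_i .
\end{equation}
Let $\sigma$ be a finite nonnegative measure on $\R$, and set $U_i:=\{t:\sigma([t-s_i,t+s_i])\ge\tau_i\}$. Then
\[
\sum_{i=1}^N\frac{\tau_i}{s_i}|U_i|\le8\,\sigma(\R).
\]
\end{lemma}
\begin{proof}
We select disjoint intervals, starting from the shortest. At stage $i=1,\dots,N$ we add, one at a time and for as long as possible, intervals $[t-s_i,t+s_i]$ with $t\in U_i$ that are disjoint from all those already selected. If $n_i$ intervals are added at stage $i$, then $\sum_in_i\tau_i\le\sigma(\R)$; in particular each stage is finite.

For every $t\in U_i$, the interval $[t-s_i,t+s_i]$ meets an interval selected at some stage $l\le i$. Since $s_l\le s_i$, the point $t$ is within $2s_i$ of the center of that interval. Thus $|U_i|\le4s_i\sum_{l\le i}n_l$, and
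\[
\sum_i\frac{\tau_i}{s_i}|U_i|\le4\sum_ln_l\sum_{i\ge l}\tau_i\le8\sum_ln_l\tau_l\le8\,\sigma(\R).\qedhere
\]
\end{proof}

\section{A weak estimate at several scales}\label{S_weak}
If $\mu=0$, the subgraph of $u$ is invariant under the free transport $(x,v)\mapsto(x+tf'(v),v)$. In general we allow the level $v$ to change by $\tau$ within time $s$, and we collect the remaining mass in an error term.

\begin{definition}\label{D_rem}
Let $\tau,s>0$. A nonnegative function $e\in L^1(B_2\times[0,1])$ is a \emph{$(\tau,s)$-remainder} if the following holds. Let $|t|\le s$, and let $\phi,\tilde\phi$ be bounded nonnegative Borel functions on $\R^n\times\R$ that vanish outside $B_2\times[0,1]$. Suppose that
\begin{equation}\label{E_dominate}
\phi(x,v)\le\tilde\phi(x+tw,v')\quad\mbox{whenever }|v'-v|\le\tau\mbox{ and }w\in\conv f'([v-\tau,v+\tau]).
\end{equation}
Then
\begin{equation}\label{E_weak}
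\int\phi\chi\,dxdv\le\int\tilde\phi\chi\,dxdv+\int\phi e\,dxdv .
\end{equation}
\end{definition}

The next theorem plays the role of \cite[Theorem 3.1]{Mar19}. Its essential feature is that the bound does not depend on the number $N$ of scales. We obtain the Lagrangian curves by regularization, as in the superposition principle \cite{Amb04}. The estimate on a single curve is carried over to phase space by Calder\'on's transference argument \cite{Cal68}.

\begin{theorem}\label{T_weak}
Let $u$ have finite entropy production and satisfy \eqref{E_M}. Let $\tau_i\in(0,1]$ and $s_i\in(0,T]$, for $i=1,\dots,N$, satisfy \eqref{E_scales}. Then there are $(\tau_i,s_i)$-remainders $e_i$ such that
\begin{equation}\label{E_sum}
\sum_{i=1}^N\frac{\tau_i}{s_i}\|e_i\|_{L^1}\le48M .
\end{equation}
\end{theorem}
\begin{proof}
\emph{Step 1. The curves.} Let $0<\e<\tau_N/2$. The subscript $\e$ denotes convolution in $(x,v)$ with a smooth probability density supported in the ball of radius $\e$. On $B_{7/2}\times\R$ set
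\[
\varrho:=(\chi+\e)_\e,\qquad X:=\frac{((\chi+\e)f')_\e}{\varrho},\qquad V:=-\frac{\mu_\e}{\varrho}.
\]
These functions are smooth and $\varrho\ge\e$. Moreover \eqref{E_kin} gives
\begin{equation}\label{E_div}
\dv_x(\varrho X)+\partial_v(\varrho V)=0 .
\end{equation}
Since $X$ is a weighted average of values of $f'$, we have
\begin{equation}\label{E_X}
X(x,v)\in\conv f'([v-\e,v+\e]).
\end{equation}
Because $\partial_v\mu=0$ for $v\notin[0,1]$, the function $\mu_\e$ does not depend on $v$ in each of the regions $v<-1/2$ and $v>3/2$. Hence $V$ is bounded on $B_3\times\R$.

For $\omega\in B_{5/2}\times\R$, let $\gamma_\omega=(\gamma^1_\omega,\gamma^2_\omega)$ be the integral curve of $(X,V)$ with $\gamma_\omega(0)=\omega$. By \eqref{E_X} and the choice of $T$, it exists for $|t|\le2T$ and stays in $B_3\times\R$. By \eqref{E_div}, the maps $\omega\mapsto\gamma_\omega(t)$ preserve the measure $\varrho\,dxdv$.

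\emph{Step 2. The deflected mass.} Set
\[
E_i:=\Big\{\omega=(x,v)\in B_2\times[0,1]:\ \max_{|t|\le s_i}|\gamma^2_\omega(t)-v|>\frac{\tau_i}2\Big\}.
\]
For $\omega\in B_{5/2}\times\R$, define a measure on the time axis by
\[
\sigma_\omega:=|\dot\gamma^2_\omega(t)|\,\one_{(-1,2)}(\gamma^2_\omega(t))\,\one_{[-T,2T]}(t)\,dt .
\]
If $t\in[0,T]$ and $\gamma_\omega(t)\in E_i$, then $\sigma_\omega([t-s_i,t+s_i])\ge\tau_i/2$. Lemma \ref{L_cover}, applied with the numbers $\tau_i/2$, therefore gives
\begin{equation}\label{E_curve}
\sum_i\frac{\tau_i}{s_i}\,\big|\{t\in[0,T]:\gamma_\omega(t)\in E_i\}\big|\le16\,\sigma_\omega(\R).
\end{equation}

We integrate \eqref{E_curve} over $B_{5/2}\times\R$ with respect to $\varrho(\omega)d\omega$. For each $t\in[0,T]$, every point of $E_i$ has the form $\gamma_\omega(t)$ with $\omega\in B_{5/2}\times\R$. By the invariance of the measure we obtain
\[
T\sum_i\frac{\tau_i}{s_i}\int_{E_i}\varrho\le16\cdot3T\int_{B_3\times(-1,2)}|V|\varrho=48T\int_{B_3\times(-1,2)}|\mu_\e|\le48TM .
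\]
Along a sequence $\e\to0$, the functions $\varrho\one_{E_i}$ converge weakly$^*$ in $L^\infty(B_2\times[0,1])$ to nonnegative functions $e_i$. These satisfy \eqref{E_sum}.

\emph{Step 3. The functions $e_i$ are remainders.} Let $|t|\le s_i$, and let $\phi,\tilde\phi$ be as in Definition \ref{D_rem} with $\tau=\tau_i$. Consider a point $\omega=(x,v)$ of $(B_2\times[0,1])\setminus E_i$. Its curve stays within $\tau_i/2$ of the level $v$ between the times $0$ and $t$. By \eqref{E_X} and $\e<\tau_i/2$, we have $\gamma^1_\omega(t)=x+tw$ with $w\in\conv f'([v-\tau_i,v+\tau_i])$. Hence $\phi(\omega)\le\tilde\phi(\gamma_\omega(t))$, and the invariance of the measure gives
\[
\int\phi\varrho\le\int\tilde\phi\varrho+\int\phi\varrho\one_{E_i}.
\]
Since $\varrho\to\chi$ in $L^1(B_2\times[0,1])$, we obtain \eqref{E_weak} in the limit.
\end{proof}

\section{Regularity of solutions}\label{S_reg}
In this section Assumption \ref{A_f} is in force, and $u$ has finite entropy production and satisfies \eqref{E_M}. Constants depend only on $n$, $\|f'\|_\infty$ and the parameters in Assumption \ref{A_f}. We set
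\[
\theta:=\frac{\kappa+1}\beta,\qquad C_0:=2^{\kappa+1}\Lambda,\qquad\eta_*:=\frac1{2C_0\Lambda}\le\frac18 .
\]

Fix a smooth even probability density $\zeta$ supported in $B_{1/2}$. Let $\psi$ be the density of $\sum_{i\ge0}2^{-i}Y_i$, where the $Y_i$ are independent random vectors with density $\zeta$. Then $\psi$ is smooth, even and supported in $\overline B_1$. Given an interval $I$ and $r>0$, put
\[
\psi_r(x):=\frac{\psi(A_I^{-1}x/r)}{r^n|\det A_I|},\qquad\chi_r(x,v):=\int\psi_r(x'-x)\chi(x',v)\,dx',
\]
and define $\zeta_r$ in the same way as $\psi_r$. The dependence on $I$ is omitted from the notation. The function $\chi_r$ takes values in $[0,1]$ and is nonincreasing in $v$. By construction $\psi_r=\zeta_r*\psi_{r/2}$, so that
\begin{equation}\label{E_nested}
\chi_r(x,v)=\int\chi_{r/2}(x+y,v)\zeta_r(y)\,dy,\qquad\operatorname{supp}\zeta_r\subset\{|A_I^{-1}y|\le r/2\}.
\end{equation}

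We first compare the values of $\chi_r$ at two nearby points. The chain of segments is modeled on \cite[Section 4]{Mar19}. Its directions are chosen by maximizing a determinant, as in Auerbach's lemma, and this gives segments of optimal length.

\begin{lemma}\label{L_chain}
Let $J\subset I\subset[0,1]$ be closed intervals with $|I|=h$ and $|J|=\eta h$, where $0<\eta\le\eta_*$. Let $r>0$, set
\begin{equation}\label{E_tau_s}
\tau:=\eta^{\theta+1}h^m,\qquad s:=C_0\eta^{-\kappa}r,
\end{equation}
and suppose that $s\le T$. Let $e$ be a $(\tau,s)$-remainder. Then there is a Borel function $g\ge0$ on $\R^n\times\R^n$ such that
\begin{equation}\label{E_g}
\int g(x,y)\,dx\le\frac{2n}{\eta h}\int_{B_2\times J}e\qquad\mbox{for every }y,
\end{equation}
and such that, for $x\in B_{3/2}$ and $|A_I^{-1}y|\le r$,
\begin{equation}\label{E_chain}
\chi_r(x,\max J)\le\chi_r(x+y,\min J)+C_1\eta+g(x,y).
\end{equation}
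Here $C_1$ is a constant.
\end{lemma}
\begin{proof}
\emph{Step 1. Choice of the levels.} Since $\eta^\theta h^m\le|J|$, we can divide $J$ into $N$ intervals $W$ of equal length $\lambda\in[\eta^\theta h^m/2,\eta^\theta h^m]$. Let $v_W$ be the center of $W$. By Assumption \ref{A_f}(2),
\begin{equation}\label{E_osc}
|a_I(v)-a_I(v_W)|\le\Lambda\eta^{\kappa+1}\qquad\mbox{for }v\in W .
\end{equation}
Call $W$ \emph{good} if
\begin{equation}\label{E_good}
\frac1\lambda\int_{B_2\times W}e\le\frac2{\eta h}\int_{B_2\times J}e .
\end{equation}
At least half of the intervals are good, so their union has measure at least $\eta h/2$. By Assumption \ref{A_f}(3), \eqref{E_osc} and $\eta\le\eta_*$, every unit vector $\xi$ satisfies
\[
\max_{W\text{ good}}|\xi\cdot a_I(v_W)|\ge\Lambda^{-1}(\eta/2)^\kappa-\Lambda\eta^{\kappa+1}\ge\frac{\eta^\kappa}{C_0}.
\]
In particular these vectors $a_I(v_W)$ span $\R^n$.

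Choose good intervals $W_1,\dots,W_n$, with centers $v_1>\dots>v_n$, that maximize $|\det(a_I(v_1),\dots,a_I(v_n))|$. By Cramer's rule, for every good $W$ the vector $a_I(v_W)$ is a linear combination of the $a_I(v_i)$ with coefficients in $[-1,1]$. Hence
\[
\sum_{i=1}^n|\xi\cdot a_I(v_i)|\ge\frac{\eta^\kappa}{C_0}\qquad\mbox{for every unit vector }\xi .
\]
The left-hand side is the support function of the parallelepiped $\{\sum_it_ia_I(v_i):|t_i|\le1\}$. This set therefore contains the closed ball of radius $\eta^\kappa/C_0$ centered at the origin. Thus every $y\in\R^n$ can be written as
\begin{equation}\label{E_decomp}
y=\sum_{i=1}^nt_i(y)f'(v_i),\qquad\mbox{with }|t_i(y)|\le s\mbox{ if }|A_I^{-1}y|\le r,
\end{equation}
where the functions $t_i$ are linear.

\emph{Step 2. One segment.} Let $\bar\chi_i(x)$ be the mean value of $\chi_r(x,\cdot)$ on $W_i$, and set
\[
g_i(x):=\frac1\lambda\int_{B_2\times W_i}\psi_r(x'-x)e(x',v)\,dx'dv .
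\]
We claim that if $|t|\le s$ and both $x$ and $x+tf'(v_i)$ lie in $B_{7/4}$, then
\begin{equation}\label{E_segment}
\bar\chi_i(x)\le\bar\chi_i(x+tf'(v_i))+C\eta+g_i(x).
\end{equation}

For $w\in\conv f'(W_i)$, the vector $b:=t(w-f'(v_i))$ satisfies, by \eqref{E_osc},
\[
|A_I^{-1}b|\le s\Lambda\eta^{\kappa+1}=C_0\Lambda\eta r\le r .
\]
Since $\psi$ is Lipschitz and supported in $\overline B_1$, it follows that $\psi_r(\cdot)\le\tilde\psi(\cdot+b)$, where
\[
\tilde\psi:=\psi_r+\frac{C\eta}{r^n|\det A_I|}\one_{\{|A_I^{-1}\cdot\,|\le2r\}} .
\]
Let $W_i'$ be obtained from $W_i$ by removing a segment of length $\tau$ at each end, and note that $\tau\le2\eta\lambda$. The functions
\[
\phi(x',v):=\psi_r(x'-x)\one_{W_i'}(v),\qquad\tilde\phi(x',v):=\tilde\psi\big(x'-x-tf'(v_i)\big)\one_{W_i}(v)
\]
satisfy \eqref{E_dominate}. They vanish outside $B_2\times[0,1]$, because $|A_I|r\le\Lambda r\le T/4$. Moreover
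\[
\int\phi\chi\ge\lambda\bar\chi_i(x)-2\tau,\qquad\int\tilde\phi\chi\le\lambda\bar\chi_i(x+tf'(v_i))+C\eta\lambda,\qquad\int\phi e\le\lambda g_i(x).
\]
So \eqref{E_segment} follows from \eqref{E_weak}.

\emph{Step 3. The chain.} Set $x_0:=x$ and $x_i:=x_{i-1}+t_i(y)f'(v_i)$, so that $x_n=x+y$. For $x$ and $y$ as in the statement, all these points lie in $B_{7/4}$, because $nT\|f'\|_\infty\le1/8$. The monotonicity of $\chi_r$ in $v$ gives
\[
\chi_r(\cdot,\max J)\le\bar\chi_1\le\bar\chi_2\le\dots\le\bar\chi_n\le\chi_r(\cdot,\min J).
\]
We alternate these inequalities with \eqref{E_segment}, applied at $x_{i-1}$ with $t=t_i(y)$. This yields \eqref{E_chain} with $g(x,y):=\sum_ig_i(x_{i-1})$. Finally, $x_{i-1}-x$ depends only on $y$, and $\|g_i\|_{L^1}$ is the left-hand side of \eqref{E_good} for $W=W_i$. This proves \eqref{E_g}.
\end{proof}

To pass from averages to point values, we apply the lemma with radii tending to zero, on intervals of summable length. Set
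\[
\eta_j:=\eta_0\,2^{-j/(2\theta+2\kappa+4)},\qquad j\ge0,
\]
where the constant $\eta_0>0$ is so small that $\sum_{j\ge0}\eta_j\le\min\{\eta_*,1/(4C_1)\}$. For $z\in\R^n\setminus\{0\}$ and $h\in(0,1]$, define
\begin{equation}\label{E_param}
r_{h,j}:=2^{-j}\Lambda|z|h^{-\ell},\qquad\tau_{h,j}:=\eta_j^{\theta+1}h^m,\qquad s_{h,j}:=C_0\eta_j^{-\kappa}r_{h,j}.
\end{equation}
Observe that $s_{h,j}\le s_{h,0}$ for all $j$.

\begin{proposition}\label{P_interval}
Let $I\subset[0,1]$ be a closed interval of length $h$, and suppose that $s_{h,0}\le T$. For each $j\ge0$ let $e_j$ be a $(\tau_{h,j},s_{h,j})$-remainder. Let $S_I$ be the set of points $x\in B_1$ such that one of the values $u(x)$, $u(x+z)$ is larger than $\max I$ and the other is at most $\min I$. Then
\[
|S_I|\le\frac Ch\sum_{j\ge0}\frac1{\eta_j}\int_{B_2\times I}e_j .
\]
\end{proposition}
\begin{proof}
Write $r_j=r_{h,j}$. Let $[v_0^-,v_0^+]$ be the interval of length $\eta_0h$ with the same center as $I$, and set $v_j^\pm:=v_{j-1}^\pm\pm\eta_jh$ for $j\ge1$. All these levels belong to $I$. Below, $G_0$ and $G_j^\pm$ denote nonnegative functions whose $L^1$ norm is at most $\frac{2n}{\eta_jh}\int_{B_2\times I}e_j$, with $j=0$ in the case of $G_0$.

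We have $|A_I^{-1}z|\le r_0$ and $|z|\le r_0\le T$. Lemma \ref{L_chain} with $J=[v_0^-,v_0^+]$ gives, for $x\in B_1$,
\begin{equation}\label{E_middle}
\chi_{r_0}(x,v_0^+)\le\chi_{r_0}(x+z,v_0^-)+C_1\eta_0+G_0(x).
\end{equation}

For $j\ge1$, apply the lemma with radius $r_j$ and $J=[v_{j-1}^+,v_j^+]$, and integrate \eqref{E_chain} against $\zeta_{r_{j-1}}(y)dy$. By \eqref{E_nested} we get, for $x\in B_{5/4}$,
\begin{equation}\label{E_up}
\chi_{r_j}(x,v_j^+)\le\chi_{r_{j-1}}(x,v_{j-1}^+)+C_1\eta_j+G_j^+(x).
\end{equation}
Next apply it with radius $r_j$ and $J=[v_j^-,v_{j-1}^-]$, at the point $x+y$ and with displacement $-y$. The same integration gives, for $x\in B_{5/4}$,
\begin{equation}\label{E_down}
\chi_{r_{j-1}}(x,v_{j-1}^-)\le\chi_{r_j}(x,v_j^-)+C_1\eta_j+G_j^-(x).
\end{equation}

We add \eqref{E_middle}, the inequalities \eqref{E_up} at $x$, and the inequalities \eqref{E_down} at $x+z$. Using the monotonicity in $v$ and the choice of $\eta_0$, we obtain for every $j$ and every $x\in B_1$
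\[
\chi_{r_j}(x,\max I)\le\chi_{r_j}(x+z,\min I)+\frac12+G(x),
\]
where $G:=G_0+\sum_{i\ge1}\big(G_i^++G_i^-(\cdot+z)\big)$. Let $j\to\infty$. By the Lebesgue differentiation theorem, $G\ge1/2$ at almost every $x\in B_1$ such that $u(x)>\max I$ and $u(x+z)\le\min I$. These points therefore have measure at most $2\|G\|_{L^1}$. The rest of $S_I$ is estimated in the same way, exchanging the roles of $x$ and $x+z$.
\end{proof}

We can now prove the main estimate. By Lemma \ref{L_flux}, it contains Theorems \ref{T_smooth} and \ref{T_rough}.

\begin{theorem}\label{T_main}
Let Assumption \ref{A_f} hold, and set $p:=1+\ell+m$. If $u:B_4\to[0,1]$ has finite entropy production and satisfies \eqref{E_M}, then
\[
\int_{B_1}|u(x+z)-u(x)|^p\,dx\le C(1+M)|z|\qquad\mbox{for all }|z|\le1 .
\]
\end{theorem}
\begin{proof}
Fix $z\ne0$, and let $H$ be the finite set of numbers $h\in\{1,1/2,1/4,\dots\}$ such that $s_{h,0}\le T$. For a fixed $j$, the pairs $(\tau_{h,j},s_{h,j})$ with $h\in H$, listed in decreasing order of $h$, satisfy \eqref{E_scales}. By \eqref{E_param},
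\[
\frac{\tau_{h,j}}{s_{h,j}}=\frac{2^j\eta_j^{\theta+\kappa+1}}{C_0\Lambda|z|}\,h^{p-1}.
\]
Theorem \ref{T_weak} therefore provides $(\tau_{h,j},s_{h,j})$-remainders $e_{h,j}$ such that
\begin{equation}\label{E_sum_h}
\sum_{h\in H}h^{p-1}\|e_{h,j}\|_{L^1}\le C\,2^{-j}\eta_j^{-(\theta+\kappa+1)}M|z| .
\end{equation}

Let $x\in B_1$ with $u(x+z)\ne u(x)$, and let $h$ be the dyadic number such that $2h<|u(x+z)-u(x)|\le4h$. If $h\notin H$, then $h^p\le h^\ell\le C|z|$. If $h\in H$, then $x\in S_I$ for some dyadic interval $I\subset[0,1]$ of length $h$. Hence, by Proposition \ref{P_interval} and \eqref{E_sum_h},
\begin{align*}
\int_{B_1}|u(x+z)-u(x)|^p\,dx&\le C|z|+\sum_{h\in H}(4h)^p\sum_{\substack{I\text{ dyadic}\\|I|=h}}|S_I|\\
&\le C|z|+C\sum_{j\ge0}\frac1{\eta_j}\sum_{h\in H}h^{p-1}\|e_{h,j}\|_{L^1}\\
&\le C|z|+CM|z|\sum_{j\ge0}2^{-j}\eta_j^{-(\theta+\kappa+2)} .
\end{align*}
The last series equals a constant times $\sum_j2^{-j/2}$, and the proof is complete.
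\end{proof}

\begin{remark}
Theorem \ref{T_main} gives $u\in W^{s,p}_\loc$ for all $s<1/p$. The non-Lebesgue points of a function in $W^{s,p}(\R^n)$ form a set of Hausdorff dimension at most $n-sp$. We thus recover the bound $n-1$ for this dimension, which was proved in \cite{Mar19}.
\end{remark}

\section{Optimality of the exponents}\label{S_opt}
Here $f(v)=(v,F(v))$ and $n=d+1$. In the spirit of \cite{DW03}, we build solutions out of many weak jumps, each of which produces little entropy.

\begin{lemma}\label{L_example}
Let $p\ge3$. Suppose that there are $v_0\in[0,1]$ and a unit vector $\xi\in\R^n$ such that
\begin{equation}\label{E_flat}
|\xi\cdot(f(v)-f(v_0))|\le C|v-v_0|^{p-1}\qquad\mbox{for all }v\in[0,1].
\end{equation}
Then there is a weak solution of $\dv f(u)=0$ in $B_4$ that has finite entropy production and satisfies \eqref{E_not}.
\end{lemma}
\begin{proof}
We assume $v_0<1$; if $v_0=1$, one uses jumps in the opposite direction. For $j\ge1$ let $h_j:=h_02^{-j^2}$, with $h_0>0$ small. Let $\xi_j$ be the unit vector in the direction of
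\[
\xi-\frac{\xi\cdot(f(v_0+h_j)-f(v_0))}{h_j}\,(1,0,\dots,0).
\]
The first component of $f(v)$ is $v$. Hence, by \eqref{E_flat}, the function $q_j(v):=\xi_j\cdot(f(v)-f(v_0))$ vanishes at both endpoints of $I_j:=[v_0,v_0+h_j]$, and $|q_j|\le Ch_j^{p-1}$ on $I_j$. Moreover $|\xi_j-\xi|\le Ch_j^{p-2}\le2^{-j}/100$ if $h_0$ is small. Consequently the slabs
\[
\Sigma_j:=\Big\{x\in B_4:2^{-j}<\xi_j\cdot x<\tfrac54\,2^{-j}\Big\}
\]
have disjoint closures.

Let $N_j:=\lceil2^{-j}h_j^{-p}\rceil$. Divide $\Sigma_j$ into $2N_j$ parallel strips of equal thickness $r_j$, so that $h_j^p/16\le r_j\le h_j^p/8$. Let $P_j$ be the union of every other strip, starting with the first, and define
\[
u:=v_0+\sum_{j\ge1}h_j\one_{P_j}.
\]
Then \eqref{E_kin} holds with
\[
\mu:=\sum_{j\ge1}q_j(v)\one_{I_j}(v)\,\partial_{\xi_j}\one_{P_j}(x),\qquad|\mu|(B_4\times\R)\le C\sum_jN_jh_j^p<\infty .
\]
Since $\mu$ has compact support in $v$, integrating \eqref{E_kin} in $v$ shows that $\dv f(u)=0$.

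For $z_j:=r_j\xi_j$ we have $|u(\cdot+z_j)-u|=h_j$ on a subset of $B_1$ of measure at least $c2^{-j}$. Therefore, if $s>1/p$,
\[
|z_j|^{-s}\|u(\cdot+z_j)-u\|_{L^q(B_1)}\ge c\,2^{-j/q}h_j^{1-ps}\longrightarrow\infty .
\]
Finally, the jump across $\{\xi_1\cdot x=1/2\}$ gives $\|u(\cdot+t\xi_1)-u\|_{L^q(B_1)}\ge ct^{1/q}$ for small $t>0$. This excludes $s>1/q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T_optimal}]
Let $k$ be the smallest admissible integer in Theorem \ref{T_smooth}. Then there is $v_0$ such that $f'(v_0),\dots,f^{(k)}(v_0)$ do not span $\R^n$; for $k=1$ this holds simply because $n\ge2$. If $\xi$ is a unit vector orthogonal to these vectors, Taylor's formula gives \eqref{E_flat} with $p=k+2$. Lemma \ref{L_example} proves the first assertion.

For the second assertion, let $d=1$ and $m=1/(\alpha\beta)>1$. Let $g$ be the $1$-periodic piecewise affine function that takes the values $0,1,-1,0$ at $0,\frac14,\frac34,1$ and is affine in between. For $i\ge0$ set
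\[
D_i:=[2^{-i-1},2^{-i}],\qquad\lambda_i:=\frac{2^{-i-1}}{\lceil2^{i(m-1)}\rceil},
\]
so that $\lambda_i$ is comparable to $2^{-im}$. Define $F$ by $F(0)=F'(0)=0$ and
\[
F'(v):=2^{-i/\alpha}g\Big(\frac{v-2^{-i-1}}{\lambda_i}\Big)\qquad\mbox{for }v\in D_i .
\]

For $v,v'\in D_i$ we have
\[
|F'(v)-F'(v')|\le C2^{-i/\alpha}(|v-v'|/\lambda_i)^\beta\le C|v-v'|^\beta .
\]
Since $F'$ vanishes at $0$ and at the endpoints of each $D_i$, it is $\beta$-H\"older continuous on $[0,1]$.

On $D_i$ the values of $F'$ are uniformly distributed in $[-2^{-i/\alpha},2^{-i/\alpha}]$. As $\alpha<1$, for every $b\in\R$ and $\delta>0$ we get
\[
|\{v\in[0,1]:|F'(v)-b|<\delta\}|\le\sum_{i\ge0}2^{-i-1}\min\{1,2^{i/\alpha}\delta\}\le C\delta^\alpha .
\]
This gives \eqref{E_LPT} when $|\xi|\ge1/4$. When $|\xi|<1/4$ we have $|\xi_0+\xi F'|\ge1/2$, and \eqref{E_LPT} is trivial. So $F$ satisfies the hypotheses of Theorem \ref{T_rough}.

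Finally, $g$ has zero mean and each $D_i$ contains a whole number of periods of $F'$. Hence $|F|\le2^{-i/\alpha}\lambda_i$ on $D_i$, which means that $|F(v)|\le Cv^{1/\alpha+m}=Cv^{p-1}$. Thus \eqref{E_flat} holds with $v_0=0$ and the unit vector $(0,1)$, and Lemma \ref{L_example} applies.
\end{proof}

\end{document}
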